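# 3-Sasakian Geometry, Hidden Tori, and a Finiteness Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in each dimension greater than seven, all but finitely many compact simply connected 3-Sasakian manifolds have positive second Betti number and a non-trivial torus of automorphisms. The reductions of their cones by these tori form a finite list. No bound on volume, curvature or isotropy is assumed. It follows that, in each complex dimension at least six, only finitely many isolated symplectic singularities are analytically $\mathbb Q$-factorial and have trivial local fundamental group. The proof rests on a structure theorem for hyperkähler cones of small volume, which also covers those of self-dual Einstein orbifolds.

## Introduction

In 1994 LeBrun and Salamon proved that each dimension contains only finitely many positive quaternionic Kähler manifolds [LS]. Equivalently, it contains only finitely many *regular* 3-Sasakian manifolds. Their conjecture that all of these are homogeneous is settled in the recent preprints [OAI, HLW].

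Without regularity, finiteness fails. Boyer, Galicki and Mann reduced spheres by weighted circle actions and found infinite families $\mathcal S(\mathbf p)$ in every dimension $4n-1\geq7$ [BGM]. Boyer, Galicki and Piccinni put weights into the Kobak–Swann quotients and found non-toric families $\mathcal M(\mathbf p)$ in dimensions 11 and 15 [BGP].

These families follow one pattern. Each member has a residual torus of automorphisms, and the reduction of its cone by that torus does not depend on $\mathbf p$. For $\mathcal M(p_1,p_2,p_3)$ it is the reduction of the minimal nilpotent orbit closure of $\mathfrak{so}(7,\mathbb C)$ by a maximal torus. We show that above dimension seven every infinite family follows this pattern.

**Theorem A.** *Let $n\geq3$. Up to isometry, all but finitely many compact simply connected 3-Sasakian manifolds $\mathcal S$ of dimension $4n-1$ have $b_2(\mathcal S)>0$ and a group of 3-Sasakian automorphisms of positive dimension.*

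**Theorem B.** *Let $n\geq 3$. There is a finite list of conical symplectic varieties with the following property. For all but finitely many $\mathcal S$ as above, a non-trivial algebraic torus acts effectively on the cone over $\mathcal S$, the action is Hamiltonian and commutes with dilations, and the reduction belongs to the list.*

Thus each dimension $4n-1\geq11$ contains only finitely many 2-connected 3-Sasakian manifolds. In particular the spheres of that dimension, standard or exotic, carry only finitely many 3-Sasakian metrics.

The hypotheses are needed. The 3-Sasakian 7-manifolds $P_k$ of [GWZ] are 2-connected with $\pi_3=\mathbb Z_k$, and lens spaces give infinitely many examples with $b_2=0$ in every dimension.

Beauville raised the problem of classifying isolated symplectic singularities with trivial local fundamental group [Bea]. By Odaka's theorem [O], an isolated symplectic singularity is the vertex of the cone over a 3-Sasakian manifold. Theorem A therefore gives

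**Corollary.** *In each dimension $2n\geq6$ there are only finitely many analytically $\mathbb Q$-factorial isolated symplectic singularities with trivial local fundamental group.*

This should be compared with the infinite four-dimensional family of [BBFJLS].

The closest earlier results are Namikawa's finiteness theorem for cones generated in bounded degree [N3] and the boundedness theorems of Jiang [J] and Xu–Zhuang [XZ], which assume a lower bound on volume. Together they show that the volume tends to zero in any infinite family. Our task is to describe that collapse. In Sections 2–4 we prove

**Theorem C.** *Let $n\geq2$. For all but finitely many cones $X$ over compact 3-Sasakian orbifolds of dimension $4n-1$, there are a torus $T\neq1$, a finite group $W\subset\operatorname{Aut}T$, a conical symplectic variety $X'$ with a Hamiltonian action of $T\rtimes W$, and a birational Poisson morphism $X\to X'/W$. This morphism is an isomorphism wherever the moment map avoids the reflection hyperplanes of $W$. The reductions of the varieties $X'$ by their tori form a finite list.*

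Kleinian singularities are a useful model: the $A$ series has $W=1$, the $D$ series has $W=\mathbb Z_2$, and $E_6,E_7,E_8$ are the exceptions. For $n=2$ the theorem applies to all compact positive self-dual Einstein orbifolds.

In Section 5 we find the restrictions that smoothness of $\mathcal S$ places on $X'$. In Section 6 we use them to show that $W$ is trivial, and we deduce Theorems A and B.

Several ideas come from elsewhere. Extracting divisors of small log discrepancy and rounding up their coefficients is a standard device in the theory of complements [Bi1]. The passage from $X$ to $X'$ is modelled on the abelianization of Coulomb branches [BFN, BF], and the degree count in Section 5 on the monopole formula for them. Our description of $X'$ is a polyhedral divisor in the sense of [AH]. Theorem A is analogous to the $\pi_2$-finiteness theorem of [PT], which requires curvature bounds.

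## 1. Cones, Valuations, and Fano Varieties

A *conical symplectic variety* is an affine variety $X=\operatorname{Spec}R$ with symplectic singularities, where $R=\bigoplus_{k\geq0}R_k$, $R_0=\mathbb C$, and the symplectic form $\omega$ has degree 2. Let $\dim X=2n\geq4$. We write $K=\mathbb C(X)$ and $\Omega=\omega^n$. Contraction with the Euler field gives a 1-form $\eta$ of degree 2 with $d\eta=\omega$.

At a smooth fixed point of a dilation $\zeta\in\mathbb C^*$, the eigenvalues form $n$ pairs with product $\zeta^2$. Hence no dilation acts as a pseudo-reflection. It follows that $Z=\operatorname{Proj}R$ is a klt Fano variety with $-K_Z=\mathcal O(2n)$.

**Definition 1.1.** The cone $X$ is *admissible* if $Z$ is K-semistable.

The cone over a compact 3-Sasakian orbifold is admissible, because its twistor space $Z$ is Kähler–Einstein [BG, Ber]. We prove Theorem C for all admissible cones. We use the following results.

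* **(R1)** A K-semistable klt Fano variety of dimension $d$ has alpha invariant at least $1/(d+1)$ [FO]. Klt Fano varieties of dimension $d$ whose alpha invariant and volume are bounded away from zero form a bounded family [J]. So do the $\epsilon$-lc Fano varieties of dimension $d$ [Bi2].
* **(R2)** There is $N=N(d)$ such that every klt Fano variety $V$ of dimension at most $d$ has a divisor $S\in|-NK_V|$ with $(V,S/N)$ log canonical [Bi1].
* **(R3)** Let $Y$ be projective and $\epsilon$-lc of dimension $d$. Let $M$ be a nef and big $\mathbb Q$-divisor with $M-K_Y$ pseudo-effective. Suppose $M$ is the sum of a pseudo-effective integral divisor and an effective divisor whose non-zero coefficients are at least 1. Then $|mM|$ is birational for some $m=m(d,\epsilon)$. This is the general form of Theorem 1.1 of [Bi3].
* **(R4)** On a klt variety, any finite set of exceptional divisors of log discrepancy at most 1 can be extracted on a $\mathbb Q$-factorial model. If the variety is Fano or affine, multi-section rings of $\mathbb Q$-divisors on that model are finitely generated [BCHM].
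* **(R5)** Reflexive logarithmic forms on a log canonical pair pull back to logarithmic forms on a log resolution [GKKP]. On a smooth projective variety such forms are closed, by Deligne's theorem.
* **(R6)** A canonical Gorenstein variety with a symplectic form on its smooth locus has symplectic singularities [N1]. It has finitely many symplectic leaves. The centre of a crepant exceptional divisor has codimension 2, and at its general point the variety is a product $\mathbb C^2/\Gamma\times\mathbb C^{2j}$ [K]. Poisson deformations of this product are induced from the standard family over $\mathfrak h_\Gamma/W_\Gamma$. Given a simultaneous resolution, the classifying map lifts to the period map into $\mathfrak h_\Gamma$ [N2].
* **(R7)** Only finitely many conical symplectic varieties of a given dimension are generated in degrees at most $m$ [N3].

All our valuations are quasi-monomial. We let $a(v)$ be the log discrepancy computed with $\Omega$, so that $a(\operatorname{ord}_E)=1+\operatorname{ord}_E\Omega$. It is unchanged when $v$ is extended to a finite field extension.

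A *Gauss extension* of a valuation $b$ from a field $L$ to $L(t_1,\dots,t_r)$ is a valuation
$$w\Big(\sum\chi_\lambda t^\lambda\Big)=\min_\lambda\big(b(\chi_\lambda)+\langle x,\lambda\rangle\big),\qquad x\in\mathbb R^r.$$
If $\Omega=\Omega_L\wedge d\log t_1\wedge\dots\wedge d\log t_r$ and $a(b)$ is computed with $\Omega_L$, then $a(w)=a(b)$.

A valuation is *invariant* if dilations preserve it. For such $v$ put
$$\delta(v)=\sup\{-v(f)/k:\ 0\neq f\in R_k,\ k>0\}.$$
The twist $v+x\deg$ has log discrepancy $a(v)+2nx$. For $x=\delta(v)$ it is centred on $X\setminus0$ and corresponds to a valuation on $Z$ with the same log discrepancy. So for admissible $X$, homogeneous $f\in R$ and $\delta(v)\geq0$, (R1) gives
$$v(f)\leq\big(a(v)+2n\,\delta(v)\big)\deg f.\tag{1.2}$$
By (R2) there is $f_0\in R_{2nN}$ such that $\Omega^N/f_0$ has at most logarithmic poles on every model. That is,
$$a(v)\geq v(f_0)/N\qquad\text{for all }v.\tag{1.3}$$

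From now on $X$ is admissible and $\epsilon>0$ is sufficiently small in terms of $n$. The letter $C$ denotes varying constants that depend only on $n$, and "bounded" refers to such constants unless we say otherwise.

## 2. Fibrations by Isotropic Tori

**Definition 2.1.** An invariant divisorial valuation $v$ of $K$ with value group $\mathbb Z$ is *$\epsilon$-short* if $a(v)=0$ and $\delta(v)\leq\epsilon$.

For such $v$, the twist $v+\delta(v)\deg$ corresponds to $e_v\operatorname{ord}_{E_v}$, where $E_v$ is a divisor over $Z$ and $e_v\geq1$ is an integer. We have
$$0<e_v\,a(E_v)=2n\,\delta(v)<1.$$
Also $v(f_0)=0$, since it is an integer lying between $-2nN\epsilon$ and $0$.

For a finite set $\mathcal V$ of $\epsilon$-short valuations, let
$$R^{\mathcal V}=\{f\in R:\ v(f)\geq0\text{ for all }v\in\mathcal V\},\qquad F=\operatorname{Frac}R^{\mathcal V}.$$

**Theorem 2.2.** *The algebra $R^{\mathcal V}$ is finitely generated. There are a torus $T$ of rank $0\leq r\leq n$, with cocharacter lattice $\Lambda$, and a finite Galois extension $L/F$, with group $W\subset GL(\Lambda)$, such that*
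$$R\otimes_{R^{\mathcal V}}L=L[\Lambda^*]=\bigoplus_{\lambda\in\Lambda^*}L\,t^\lambda .$$
*The torus preserves $\eta$. The vector field $\xi_u$ of $u\in\Lambda$ has Hamiltonian $\mu_u=\eta(\xi_u)$. The functions $\mu_u$ have degree 2, are integral over $R^{\mathcal V}$, and generate $L$ over $F$.*

**Proof.** Let $\pi:Y\to Z$ extract the divisors $E_v$. The space
$$\{f\in R_k:\ v(f)\geq-m\text{ for all }v\in\mathcal V\}$$
consists of the sections of $k\pi^*\mathcal O(1)-\sum_v(k\delta(v)-m)E_v/e_v$. By (R4), the sum of these spaces over $k,m\geq0$ is finitely generated. So is its part $R^{\mathcal V}$ with $m=0$.

Taking Proj with respect to $m$ gives a normal variety $\overline X$, projective over $\operatorname{Spec}R^{\mathcal V}$ with connected fibres. It contains $X$ as the complement of a reduced divisor $E$. This divisor supports a relatively ample divisor, and its components belong to $\mathcal V$. Since $a(v)=0$, the form $\Omega$ trivializes $K_{\overline X}+E$. Since $f_0\in R^{\mathcal V}$, inequality (1.3) shows that $(\overline X,E)$ is log canonical.

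The form $\eta$ has non-negative logarithmic order along $v+\delta(v)\deg$. As $\eta$ has degree 2, its logarithmic order along $v$ is an integer at least $-2\epsilon$, hence non-negative. Thus $\eta$ is a logarithmic form on $(\overline X,E)$. By (R5), its restriction to a general fibre $\Phi$ is closed. So $\Phi$ is isotropic.

The form $\omega$ is also logarithmic, and $\omega^n$ trivializes $K_{\overline X}+E$. Hence the Poisson bivector is logarithmic along $E$, and $R^{\mathcal V}$ is closed under the bracket.

Hamiltonian fields of functions from the base span $(T\Phi)^\perp\supset T\Phi$. Those tangent to $\Phi$ are the fields of local Casimir functions of the base. So $T\Phi$ is generically spanned by commuting vector fields which are tangent to $E\cap\Phi$ and preserve the relative volume form.

These fields generate a commutative linear algebraic group. It acts on $\Phi$ with a dense orbit, necessarily free, on which the volume form is a Haar form. An additive factor would give this form a double pole on some model, contrary to log canonicity. So the group is a torus, $\Phi$ is a toric variety, and the polar locus $E\cap\Phi$ is its boundary.

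The generic fibre of $X$ is therefore a torsor under the $F$-torus $\operatorname{Aut}^0(\Phi,E\cap\Phi)$. Let $L$ be the splitting field of that torus. Over $L$ the torsor is trivial.

Logarithmic forms on a complete toric variety are invariant, so $\mu_u\in L$. By construction $\iota_{\xi_u}\omega$ comes from the base. Hence $\mathcal L_{\xi_u}\eta=\iota_{\xi_u}\omega+d\mu_u$ has weight zero. A Lie derivative along $\xi_u$ has no component of weight zero, so $\mathcal L_{\xi_u}\eta=0$ and $\mu_u$ is a Hamiltonian for $\xi_u$. In particular $u\mapsto\mu_u$ is injective, which gives $L=F(\mu)$. Dilations commute with $T$, so $\deg\mu_u=2$.

Finally, let $u$ be the cocharacter of a component of $E\cap\Phi$. Then $\mu_u$ is the residue of $\eta$ along that component. On a log resolution this residue is a regular function on a divisor which is proper and surjective over $\operatorname{Spec}R^{\mathcal V}$. So $\mu_u$ is integral. These $u$ span $\Lambda_{\mathbb Q}$. ∎

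We may discard all members of $\mathcal V$ except the components of $E$ that dominate the base. This leaves $F$ unchanged and makes $R^{\mathcal V}=R\cap F$. We call the resulting data an *$\epsilon$-fibration* of rank $r$. The empty set gives one of rank zero.

The cocharacters of the boundary components form a $W$-stable set $\mathcal U\subset\Lambda$. We put
$$|\lambda|=\max_{u\in\mathcal U}|\langle u,\lambda\rangle|,$$
so that $|\lambda|\geq1$ for every non-zero weight. By Jordan's theorem there are only finitely many possible pairs $(\Lambda,W)$ for each $n$.

## 3. Abelianization of the Cone

Fix an $\epsilon$-fibration. Let $\widetilde X=\operatorname{Spec}\widetilde R$ be the normalization of $X$ in $KL$. Put
$$A=\widetilde R\cap L,\qquad B=\operatorname{Spec}A,\qquad R'_\lambda=\widetilde R\cap L\,t^\lambda,\qquad R'=\bigoplus_\lambda R'_\lambda .$$
The ring $A$ is the integral closure of $R^{\mathcal V}$ in $L$, and every $R'_\lambda$ is non-zero. We choose the $t^\lambda$ homogeneous and write $\Omega=\Omega_B\wedge d\log t_1\wedge\dots\wedge d\log t_r$. The $\mu_u$ define a map $\mu:B\to\mathfrak t^*$, where $\mathfrak t=\Lambda\otimes\mathbb C$.

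Every $f\in L[\Lambda^*]$ is a sum of weight components $f_\lambda$. A prime divisor of $\widetilde X$ is *vertical* if its valuation $w$ is non-trivial on $L$. The vertical divisors cut $\widetilde R$ out of $L[\Lambda^*]$.

For a reflection $s\in W$ choose a primitive $u_s\in\Lambda$ with $su_s=-u_s$. Put $\alpha_s=\mu_{u_s}$, and define $\beta_s\in\Lambda^*$ by
$$s\lambda=\lambda-\langle u_s,\lambda\rangle\beta_s .$$

**Lemma 3.1.** *Let $w$ be a vertical prime divisor. If $\widetilde X\to X$ is unramified at $w$, then $w$ is a Gauss valuation. Otherwise the inertia group is generated by a reflection $s$, and $w(\alpha_s)=1$. In that case, if all weights of $f\in L[\Lambda^*]$ satisfy $|\langle u_s,\lambda\rangle|\leq\rho$, then $w(\alpha_s^{2\rho}f_\lambda)\geq w(f)$.*

**Proof.** Let $I$ be the inertia group. At the image of $w$, the variety $\widetilde X/I$ is étale over $X$, hence symplectic. Let $z$ be a local equation of the divisor there.

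Take $\varphi\in\mathbb C(\mu)^I$ with $w(\varphi)\geq0$. Its Hamiltonian field $H_\varphi$ is regular and kills $L$, so it is tangent to the divisor. Hence it is logarithmic at $w$, meaning that $w(H_\varphi f)\geq w(f)$ for all $f$. If $I=1$, apply this to the $\mu_u$ and separate the weights by Lagrange interpolation. We get $w(f_\lambda)\geq w(f)$, so $w$ is a Gauss valuation.

Suppose $I\neq1$. The centre of $w$ on $\mathfrak t^*$ is fixed pointwise by $I$. Since $H_\varphi t^\lambda=(\partial_\lambda\varphi)t^\lambda$, all partial derivatives of $\varphi$ are regular at $w$. Restricting $d\varphi=\sum\partial_i\varphi\,d\mu_i$ to the divisor shows that the residue of $\varphi$ is algebraic over the function field of the centre. But the restriction of $w$ to $\mathbb C(\mu)^I$ is divisorial. So the centre is a hypersurface, and $I$ is generated by a reflection $s$.

Write $\alpha_s^2=z^m\psi$ with $\psi$ a unit. Then $m=w(\alpha_s)$ is odd, because $s\alpha_s=-\alpha_s$. Both $H_z$ and $zH_\psi$ are logarithmic, so
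$$H_{\alpha_s^2}t^\lambda/t^\lambda=2\langle u_s,\lambda\rangle\alpha_s$$
has order at least $2(m-1)$. Thus $m\geq2m-2$, and $m=1$.

For the last claim, use the logarithmic fields $\alpha_s\xi_{u_s}$ and $\xi_u$ with $su=u$. The interpolation polynomial has degree at most $2\rho$ in $\xi_{u_s}$. ∎

Let $h=\prod\alpha_s^2\in R^{\mathcal V}$, the product over the reflections that occur as inertia. Each $u_s$ divides a non-zero vector $u-su$ with $u\in\mathcal U$, so $|\langle u_s,\lambda\rangle|\leq2|\lambda|$. For $f\in\widetilde R$, Lemma 3.1 gives
$$h^{2\rho}f_\lambda\in R',\qquad\rho=\max\{|\lambda|:f_\lambda\neq0\}.\tag{3.2}$$
In particular $R'[1/h]=\widetilde R[1/h]$.

**Lemma 3.3.** *Every weight of an element of $\widetilde R_k$ satisfies $|\lambda|\leq C\epsilon k$.*

**Proof.** For $u\in\mathcal U$, the valuation $v_u(f)=\min\{\langle u,\lambda\rangle:f_\lambda\neq0\}$ extends a member of $\mathcal V$. By integrality $v_u\geq-\epsilon k$ on $\widetilde R_k$.

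If $f$ has a single weight $\lambda$, apply (1.2) to its norm. This gives $\sum_{\sigma\in W}\langle u,\sigma\lambda\rangle\leq2n|W|\epsilon k$. Each term is at least $-\epsilon k$, so the claim holds for $f$. For general $f$, (3.2) now gives $\rho\leq C\epsilon(k+2\rho\deg h)$, and the claim follows because $\epsilon$ is small. ∎

**Lemma 3.4.** *Let $b$ be an invariant valuation of $L$ centred on $B\setminus0$. It has an invariant Gauss extension $w$ with $0\leq\delta(w|_K)\leq C\epsilon\,b(h)$. Moreover $b(f)\leq C\,a(b)\deg f$ for every homogeneous $f\in A$.*

**Proof.** The function $d(\lambda)=\inf\{b(\chi):\chi t^\lambda\in R'\}$ is finite and subadditive, and $d(0)=0$. By the Hahn–Banach theorem it dominates a linear function. So $b$ has a Gauss extension $w$ that is non-negative on $R'$. By (3.2) and Lemma 3.3 we have $w\geq-C\epsilon k\,b(h)$ on $R_k$. Also $\delta(w|_K)\geq 0$, since the centre of $b$ is not the vertex.

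For homogeneous $f\in R^{\mathcal V}$, inequality (1.2) now gives
$$b(f)\leq\big(a(b)+C\epsilon\,b(h)\big)\deg f .$$
Taking $f=h$ bounds $b(h)$ by $C\,a(b)$. This proves the second claim on $R^{\mathcal V}$, and taking norms proves it on $A$. ∎

**Proposition 3.5.** *The variety $B$ is canonical, and $\Omega_B$ trivializes $K_B$. The algebra $R'$ is finitely generated, and $X'=\operatorname{Spec}R'$ is a conical symplectic variety with a Hamiltonian action of $T\rtimes W$.*

**Proof.** By Lemma 3.4 and twisting, $a(b)>0$ for every non-trivial invariant valuation centred on $B$.

Let $w$ be a vertical prime divisor. Put $b=w|_L$ and $\overline w(f)=\min_\lambda w(f_\lambda)$. We claim that $b$ has value group $\mathbb Z$ and that $a(b)=1$. If $w$ is unramified, then $a(b)=a(w)=1$, and $a(b)$ lies in the value group of $b$.

If $w$ is ramified, then $b(\alpha_s)=1$ and $a(w)=2$. Rescale the $t^\lambda$ by powers of $\alpha_s$ so that $w(t^\lambda)=0$. Then $w$ is centred on the regular scheme $\operatorname{Spec}\mathcal O_b\times T$, inside the fixed locus of $s$. That locus has codimension at least 2. If the centre has codimension $q$, then
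$$2=a(w)\geq q+a(b)-1 .$$
Since $a(b)$ is a positive integer, $a(b)=1$ and $q=2$. Equality also shows that
$$w\ \text{ is the ordinary blow-up of a component of the fixed locus of } s.\tag{3.6}$$

Since $A=\widetilde R\cap L$, every prime divisor of $B$ occurs as such a $b$. So $\Omega_B$ has no zeros or poles, and $B$ is canonical.

Extract the finitely many exceptional $b$ on a model $B^\sharp$. Then
$$R'_\lambda=H^0(B^\sharp,D(\lambda))\,t^\lambda,\qquad D(\lambda)=\sum_b\ \min_{w|_L=b}w(t^\lambda)\cdot b .\tag{3.7}$$
The function $D$ is linear on the cones of a rational fan, so $R'$ is finitely generated by (R4).

The variety $X'$ is normal, and its vertical divisors are among the $\overline w$. So $\Omega$ trivializes $K_{X'}$. A non-trivial $T$-invariant valuation centred on $X'$ is a Gauss extension of a valuation centred on $B$, which is non-trivial because all weights occur in $R'$. Hence $X'$ is canonical.

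By (R6) it remains to see that $R'$ is closed under the bracket. Only the ramified $w$ need checking. In Darboux coordinates on $X$ that include $\alpha_s^2$, the bivector is $\pm\partial_{\alpha_s}\wedge\xi_{u_s}$ plus regular terms. Since $\xi_{u_s}$ acts on $R'_\lambda$ by a scalar, brackets of elements of $R'$ are regular at $w$. ∎

For generic $\theta\in\Lambda^*$, let $\widehat B\to B$ be the GIT quotient of $X'$ at $\theta$. It is projective and birational. Write $B_c$ and $\widehat B_c$ for the fibres over $c\in\mathfrak t^*$, so that $B_0$ is the reduction of $X'$. Write $B^s$ and $\widehat B^s$ for the divisors $\alpha_s=0$.

**Proposition 3.8.**

(i) *The map $\mu:B\to\mathfrak t^*$ is flat, and its fibres are irreducible symplectic varieties. The preimage of a linear subspace is normal and irreducible.*

(ii) *The family $\widehat B\to\mathfrak t^*$ is analytically locally trivial. Each $\widehat B_c\to B_c$ is crepant and birational, and $\widehat B\to B$ is small.*

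(iii) *Each $R'_\lambda$ is reflexive. There are pairwise non-proportional primitive $\gamma_j\in\Lambda$ and integers $m_j\geq1$ such that $R'_\lambda R'_{-\lambda}$ agrees in codimension one with the ideal generated by*
$$Q_\lambda=\prod_j\mu_{\gamma_j}^{\,m_j|\langle\gamma_j,\lambda\rangle|}.$$
*Away from the divisors $\mu_{\gamma_j}=0$, the divisor $D(\lambda)$ on $B$ is linear in $\lambda$.*

(iv) *A prime divisor $w$ of $\widetilde X$ with $w(\alpha_s)>0$ restricts on $L$ to $\operatorname{ord}_{B^s}$. An inertia reflection $s$ acts trivially on $B^s$.*

**Proof.** Near a point of $X'$ with finite stabilizer, choose functions $q_j$, invariant under the stabilizer, with $\det(\xi_iq_j)\neq0$. The flows of the $q_j$ and $\mu_i$ split $X'$ as a product of a smooth germ of dimension $2r$ and a symplectic slice. So $\widehat B\to\mathfrak t^*$ is locally trivial, and its fibres are locally finite symplectic quotients of the slices. These finite groups act freely in codimension one.

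Both $\widehat B$ and $B$ have rational singularities. Push forward the Koszul resolution of $\mathcal O_{\widehat B_c}$. The result is the Koszul complex of $\mu-c$ on $B$, which therefore has cohomology only in degree zero. So $\mu$ is flat, and $\mathcal O_{B_c}$ is the direct image of $\mathcal O_{\widehat B_c}$. Thus $B_c$ is normal, and $\widehat B_c\to B_c$ is birational and crepant. The normal cone $B_0$ is irreducible, and so is each $B_c$, since it degenerates to $B_0$. This gives (i).

Suppose $\gamma\in\Lambda$ fixes a point of $X'$. On the fixed locus of $\gamma$ in each symplectic leaf, $\mu_\gamma$ is locally constant. Being homogeneous, it vanishes there. So $\widehat B\to B$ is an isomorphism over the complement of finitely many hyperplanes in $\mathfrak t^*$. Since it is birational on every fibre, it is small. This gives (ii).

A vertical prime divisor of $X'$ has finite generic stabilizer, so it meets the stable locus for some generic $\theta$. By (ii) it dominates a divisor of $B$. Hence $R'_\lambda$ is reflexive.

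For a prime divisor $b$ of $B$, the coefficient of $b$ in $D(\lambda)$ is the minimum of $\lambda$ on a lattice polytope. Every lattice direction $\gamma$ of this polytope fixes the closed orbit over the general point of $b$, so $\mu_\gamma$ vanishes on $b$. By (i), the polytope is a point or a segment, and in the second case $b=\{\mu_\gamma=0\}$. Take for $\gamma_j$ and $m_j$ the directions and lattice lengths of these segments. This gives (iii).

The divisor $B^s$ is canonical by (i), so $(B,B^s)$ is plt by inversion of adjunction. The only divisorial $b$ centred on $B$ with $a(b)=1\leq b(\alpha_s)$ is then $\operatorname{ord}_{B^s}$. This gives (iv). ∎

We call the divisors $\mu_{\gamma_j}=0$ the *walls*.

## 4. Boundedness of the Base

**Lemma 4.1.** *Let $V$ be a klt Fano variety of dimension $d$, and let $0<\epsilon'\leq1/2$. Let $Y\to V$ be a $\mathbb Q$-factorial model extracting exactly the divisors of log discrepancy at most $\epsilon'$, and let $E$ be their sum. If $-(K_Y+E)$ is big, then $\operatorname{vol}(-K_V)\geq c(d,\epsilon')>0$.*

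**Proof.** Write the pull-back of $-K_V$ as $D=-(K_Y+\Delta)$. Then $Y$ is $\epsilon'$-lc and $E/2\leq\Delta\leq E$.

Suppose $K_Y+\tau D$ is not pseudo-effective, where $\tau$ is a positive integer. Since $D$ is semiample, the minimal model program for this divisor ends with a Mori fibre space that is still $\epsilon'$-lc. By (R1), its general fibre is covered by complete intersection curves $\Gamma$ in the smooth locus with $-K\cdot\Gamma\leq c_1(d,\epsilon')$.

The divisor $-(K_Y+E)$ is integral and big, and $D$ exceeds it by an effective divisor. So the transform of $D$ has degree at least 1 on $\Gamma$, and $\tau<c_1$. Taking $c_1$ to be an integer, we conclude that
$$K_Y+c_1D=(c_1-1)D-\Delta$$
is pseudo-effective.

Put $M=4c_1D$. The integral divisor $\lfloor M\rfloor-E\geq M-4\Delta$ is pseudo-effective. The difference $M-(\lfloor M\rfloor-E)$ has non-zero coefficients at least 1. Also $M-K_Y=M+D+\Delta$ is big. Now (R3) applies. ∎

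For any $\epsilon$-fibration, $V=\operatorname{Proj}A$ is a klt Fano variety with $-K_V=\mathcal O(2n)$. Indeed, $\mu$ is smooth in codimension one. At such a fixed point, a dilation $\zeta$ has $r$ eigenvalues $\zeta^2$ and $n-r$ pairs with product $\zeta^2$, so it is not a pseudo-reflection. By Lemma 3.4, the alpha invariant of $V$ is bounded away from zero.

**Theorem 4.2.** *Every sequence of admissible cones of dimension $2n$ has a subsequence carrying $\epsilon_i$-fibrations, with $\epsilon_i\to0$, such that the $V_i=\operatorname{Proj}A_i$ form a bounded family. The $A_i$ are generated in degrees at most $m$, with $m$ independent of $i$.*

**Proof.** Among all subsequences and all $\epsilon_i$-fibrations of constant rank with $\epsilon_i\to0$, choose those of maximal rank $r$. We claim that $\operatorname{vol}(-K_{V_i})$ is bounded away from zero.

If not, pass to a subsequence on which it tends to zero. By Lemma 4.1 there are $\epsilon_i'\to0$ for which $-(K_Y+E)$ is not big. We drop the index $i$.

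Let $G$ be a component of $E$, and consider the valuation
$$b_G=2nN\operatorname{ord}_G-N\,a(G)\deg$$
of $L$. It has $a(b_G)=0$. Since $a(G)<1/N$, the divisor $G$ is a log canonical place of the complement on $V$ given by (R2). So $b_G$ vanishes on an element of degree $2nN$, and it follows that $b_G$ is integer-valued.

By Lemma 3.4 and twisting, $b_G$ has an invariant Gauss extension with $\delta\leq C\epsilon'$. We make its values on the $t^\lambda$ integral by adding a combination of $r$ independent elements of $\mathcal U$ with coefficients in $[0,1]$. By Lemma 3.3 this changes $\delta$ by at most $C\epsilon$. Restricting to $K$ and normalizing, we obtain a $C(\epsilon+\epsilon')$-short valuation.

Add these valuations to $\mathcal V$. The new algebra lies in
$$\{f\in A:\ b_G(f)\geq0\text{ for all }G\}.$$
In degrees divisible by $2n$ this is the section ring of $-(K_Y+E)$, so it has smaller dimension than $A$. The new fibrations have rank greater than $r$, a contradiction.

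The $V_i$ are now bounded by (R1), and a fixed multiple of $-K_{V_i}$ is very ample. Kawamata–Viehweg vanishing and Castelnuovo–Mumford regularity then bound the degrees of the generators of $A_i$. ∎

**Proof of Theorem C.** For any $\epsilon$-fibration, the inclusion $(R')^W\subset R$ gives a Poisson morphism $X\to X'/W$ that is an isomorphism where $h\neq0$. By (R7) it suffices to find $m$ such that all but finitely many cones have a fibration of positive rank with $B_0$ generated in degrees at most $m$.

If there were no such $m$, we could choose pairwise non-isomorphic cones $X_m$, with $X_m$ failing the condition for $m$. Apply Theorem 4.2 to this sequence. Rank zero would mean $A=R$, which (R7) excludes. Positive rank contradicts the choice of the $X_m$. ∎

## 5. Local Obstructions to Smoothness

In the last two sections $n\geq3$, and $X\setminus0$ is smooth and simply connected. Fix an $\epsilon$-fibration.

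By purity of the branch locus, $W$ is generated by its inertia reflections. Every reflection in $W$ is then conjugate to one of them, and so fixes its divisor $B^s$ pointwise. Hence the stabilizer $W_p$ of $p\in B$ is generated by the $s$ with $\alpha_s(p)=0$.

**Definition 5.1.** A point $p\in B\setminus0$ is *conical* if $\widehat{\mathcal O}_p$ is the completion of a positively graded algebra in such a way that:

(a) $W_p$ preserves degrees;

(b) those $\alpha_s$ and $\mu_{\gamma_j}$ that vanish at $p$ are homogeneous of degree 2;

(c) the canonical module has a homogeneous generator of degree $2n$;

(d) every Weil divisor is linearly equivalent to a homogeneous one.

Let $\operatorname{ord}$ denote the order in this grading. We define a $W_p$-invariant seminorm on $\Lambda^*$ by
$$\|\lambda\|_p=\lim_{k\to\infty}\tfrac1k\operatorname{ord}\big(R'_{k\lambda}R'_{-k\lambda}\big).$$

**Lemma 5.2.** (i) *Every $p\neq0$ at which $\mu$ is smooth is conical, and $\|\lambda\|_p=2\sum m_j|\langle\gamma_j,\lambda\rangle|$, summed over the walls through $p$.*

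(ii) *Let $E$ be an exceptional divisor of $\widehat B^s\to B^s$. A general point $p$ of its image is conical, with $W_p=\langle s\rangle$. Every non-zero homogeneous $\psi\in\widehat{\mathcal O}_p/(\alpha_s)$ satisfies $\operatorname{ord}_E\psi\leq\deg\psi$.*

**Proof.** For (i), give degree 2 to $\mu-\mu(p)$ and degree 1 to $W_p$-invariant coordinates along the fibre. Then use Proposition 3.8(iii).

For (ii), note that $E$ dominates the hyperplane $\alpha_s=0$, because every $\widehat B_c\to B_c$ is birational. So $c=\mu(p)$ is general in that hyperplane, and $W_p=\langle s\rangle$. By (R6), the germ of $B_c$ at $p$ is $\mathbb C^2/\Gamma\times\mathbb C^{2j}$. In particular $r<n$, and the image of $E$ has dimension $2n-r-3\geq n-2>0$. So $p\neq0$.

Near the fibre over $p$, the locally trivial family $\widehat B$ has transversally Kleinian singularities. Resolving them gives a simultaneous resolution of $B$ near $p$. By the Duistermaat–Heckman formula, the periods of the reduced form on the vanishing cycles are affine functions of $c$. They vanish on $\alpha_s=0$, where the singularity persists. So the period map is $\alpha_s\kappa$ for a constant $\kappa\in\mathfrak h_\Gamma$.

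Since $s$ acts trivially on $B^s$, the family $B$ is pulled back from $B/s\to\mathfrak t^*/s$. Apply (R6) to that deformation. We find that the formal germ of $B$ at $p$ is a smooth germ times the Kleinian family induced by $\alpha_s\mapsto\alpha_s\kappa$, and that $s$ only changes the sign of $\alpha_s$.

Give the Kleinian family its usual grading, and grade the smooth factor as in (i). Then (a)–(c) hold. Line bundles on the simultaneous resolution are determined by their degrees on the exceptional curves, and all degrees are attained by equivariant bundles. This gives (d).

Finally, a homogeneous polynomial of degree $k>0$ on $\mathbb C^2$ has log canonical threshold at least $1/k$. Since $E$ is crepant, the inequality follows. ∎

For a conical point $p$, put $R'_p=R'\otimes_A\widehat{\mathcal O}_p$ and $\widetilde R_p=\widetilde R\otimes_A\widehat{\mathcal O}_p$. Let $h_p$ be the product of the $\alpha_s^2$ with $s\in W_p$.

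**Lemma 5.3.** *The grading of $\widehat{\mathcal O}_p$ extends to a $W_p$-invariant real grading of $R'_p$ in which every non-zero homogeneous element of weight $\lambda$ has degree at least $\|\lambda\|_p/(r+1)$. The ring $\widetilde R_p\subset R'_p[1/h_p]$ contains the homogeneous components of its elements.*

**Proof.** By (b), (d) and Proposition 3.8(iii), we can rescale the $t^\lambda$ so that $R'_p=\bigoplus I_\lambda t^\lambda$ with homogeneous fractional ideals $I_\lambda$.

For $\sigma\in W_p$, the ratio $\sigma(t^\lambda)/t^{\sigma\lambda}$ is then a homogeneous element times a unit in $1+\mathfrak m$. These units form a cocycle of a finite group with values in a uniquely divisible group. A further rescaling removes them.

Each $x\in\Lambda_{\mathbb R}$ defines a grading with $\deg t^\lambda=\langle x,\lambda\rangle$, and $W_p$ permutes these gradings by affine maps. Let $P$ be the set of $x$ for which $R'_p$ has no negative degrees. The least degree in $I_\lambda$ is subadditive in $\lambda$. By Hahn–Banach, $P$ is a non-empty compact convex set whose width in the direction $\lambda$ is $\|\lambda\|_p$.

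Use the centroid of $P$. It is $W_p$-invariant, and the value of $\lambda$ there exceeds its minimum on $P$ by at least $1/(r+1)$ of the width. This proves the first claim.

The Euler derivation of this grading preserves $R'_p[1/h_p]$. By Lemma 3.1, (3.6) and Proposition 3.8(iv), the remaining valuations that define $\widetilde R_p$ are of two kinds. Some are Gauss extensions of $\operatorname{ord}_{\alpha_s}$, and the derivation preserves their rings because $\alpha_s$ is homogeneous. The others are blow-ups of components of the fixed locus of $s$, and it preserves their rings because it commutes with $s$.

So the derivation preserves $\widetilde R_p$. The elements of $\widetilde R_p$ with weights in a given finite set form a finite $\widehat{\mathcal O}_p$-module. This module is complete and stable under the derivation, hence graded. ∎

The next proposition is where smoothness is used.

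**Proposition 5.4.** *There is $C_0=C_0(n)$ such that no conical point $p$ and non-zero $u\in\Lambda$ satisfy*
$$\|\lambda\|_p\geq C_0\Big(|\langle u,\lambda\rangle|+\max_{s\in W_p}|\langle u_s,\lambda\rangle|\Big)\qquad\text{for all }\lambda .$$
*The maximum is over reflections, and is zero if there are none.*

**Proof.** Suppose the inequality holds, and use the grading of Lemma 5.3. Let $f\in\widetilde R_p$ be non-zero and homogeneous of degree $k$. Let $\rho$ be the largest value of the bracket on the weights of $f$, attained at $\lambda$. By Lemma 3.1 we have $h_p^\rho f_\lambda\in R'_p$. Hence
$$k+\rho\deg h_p\geq C_0\,\rho/(r+1).$$
For large $C_0$ this gives $k\geq(2n+1)\rho$. So $\widetilde R_p$ has no negative degrees, and $\xi_u$ kills every homogeneous element of degree at most $2n$.

The order valuation is therefore non-negative on $R$. Its centre $x\in X$ lies over the image of $p$ in $B/W$. So $x$ is not the vertex, and $X$ is smooth there. Choose $f_1,\dots,f_{2n}\in R$ such that $df_1\wedge\dots\wedge df_{2n}/\Omega$ is a unit at $x$.

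By (c), $\Omega$ is a unit times a homogeneous form of degree $2n$. Expanding the $f_i$, we find homogeneous components whose degrees add up to $2n$ and whose differentials are independent. Each has degree at most $2n$, so all are killed by $\xi_u\neq0$. This is impossible. ∎

**Corollary 5.5.** *The number of walls and the multiplicities $m_j$ are bounded. If $W\neq1$ acts irreducibly on $\mathfrak t$, then $\deg Q_{\beta_s}$ is bounded for every reflection $s$.*

**Proof.** We apply Proposition 5.4 and Lemma 5.2(i) at a general point $p$ over a linear subspace of $\mathfrak t^*$. If the subspace has codimension at most 2, its preimage has dimension at least $n-2>0$, so $p\neq0$. Taking $p$ on a wall bounds $m_j$.

Next let $\Pi\subset\mathfrak t$ be a rational plane, and take $p$ over its annihilator. Suppose $\Pi$ contains some $u_s$. Then $s$ permutes the lines $\mathbb C\gamma_j\subset\Pi$ and fixes at most two of them. Every other pair $\gamma,s\gamma$ contributes at least $2|\langle u_s,\lambda\rangle|$ to $\|\lambda\|_p$, because $\gamma-s\gamma$ is a non-zero multiple of $u_s$. This holds for every reflection in $W_p$. So $\Pi$ contains a bounded number of the $\gamma_j$.

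Suppose instead that $\Pi$ contains no $u_s$, and fix an integer $M\geq C_0$. Then $\Pi$ cannot contain distinct $\gamma_i\equiv\gamma_j\pmod{M\Lambda}$, as one sees by taking $u=(\gamma_i-\gamma_j)/M$.

Now let $\gamma_i$ be proportional to no $u_s$. Every $\gamma_j$ congruent to it lies in one of the boundedly many planes spanned by $\gamma_i$ and some $u_s$. So each congruence class contains a bounded number of the $\gamma_j$. This proves the first claim.

Let $W$ be irreducible. If $r<n$, take $p$ general in $B_0$. Then $W_p=W$ and $\|\lambda\|_p=\deg Q_\lambda$. Invariance of the seminorm gives
$$\|\lambda\|_p\geq\tfrac12\|\lambda-s\lambda\|_p=\tfrac12|\langle u_s,\lambda\rangle|\,\|\beta_s\|_p .\tag{5.6}$$
The same holds for the conjugates of $u_s$, which span $\mathfrak t$. Since there are finitely many pairs $(\Lambda,W)$, Proposition 5.4 bounds $\|\beta_s\|_p$.

If $r=n\geq3$, it suffices to bound each $\gamma=\gamma_j$. Outside a finite set, a primitive vector lies in at most one plane spanned by two of the $u_s$. By irreducibility, the $u_s$ outside any given plane span $\mathfrak t$. So if $\gamma$ is large, there is a reflection $s$ such that $|\langle\gamma,\beta_s\rangle|$ is large and the plane spanned by $\gamma$ and $u_s$ contains no other $u_{s'}$. Over the annihilator of that plane, $W_p=\langle s\rangle$ and
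$$\|\lambda\|_p\geq2|\langle\gamma-s\gamma,\lambda\rangle|=2|\langle\gamma,\beta_s\rangle|\,|\langle u_s,\lambda\rangle| .$$
This contradicts Proposition 5.4. ∎

## 6. Symmetries and the Second Betti Number

**Theorem 6.1.** *Suppose $A$ is generated in degrees at most $m$. If $\epsilon$ is sufficiently small in terms of $n$ and $m$, then $W=1$.*

**Proof.** In this proof bounds may also depend on $m$. Suppose $W\neq1$. We construct a function of non-zero weight and bounded degree, contradicting Lemma 3.3.

*Step 1: passage to an irreducible factor.* Write $W=W_1\times W_2$ with $W_1$ a non-trivial irreducible reflection group. Let $T_1\subset T$ be the torus generated by the $u_s$ with $s\in W_1$. Fix a reflection $s\in W_1$, and put $\alpha=\alpha_s$.

By Lemma 3.3, the valuation $v_{u_s}$ restricts to a $C\epsilon$-short valuation of $K$. The weights of an element of $R$ form a $W$-stable set, and the conjugates of $u_s$ add up to zero. So $v_{u_s}(f)\geq0$ holds exactly when $f$ is $T_1$-invariant. This one valuation therefore defines a $C\epsilon$-fibration with torus $T_1$, group $W_1$ and base ring
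$$A_1=\big(\widetilde R\cap(KL)^{T_1}\big)^{W_2}.$$

We need a homogeneous $\varphi\in A_1$ of bounded degree, not divisible by $\alpha$, such that the moment map of $\operatorname{Spec}A_1$ is smooth where $\varphi\neq0$.

Choose $2(n-r)$ generators of $A$ such that the Pfaffian $J$ of their brackets does not vanish identically on $B^s$. If $r=n$, take $J=1$. Then $\mu$ is smooth where $J\neq0$. Let $h_2$ be the part of $h$ belonging to $W_2$, and let $\varphi$ be the $W_2$-norm of
$$J\,h_2\prod_{\gamma_j\notin\mathfrak t_1}\mu_{\gamma_j}.$$
Its degree is bounded by Corollary 5.5. It is not divisible by $\alpha$, since $\alpha$ is prime in $A$ and divides none of the factors.

By Lemma 3.1, $\operatorname{Spec}A_1$ agrees with $(X'/\!/T_1)/W_2$ where $\varphi\neq0$. On that set $W_2$ acts freely, and $X'/\!/T_1\to B$ is a $T/T_1$-torsor by Proposition 3.8(iii). So the moment map is smooth there.

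From now on all notation refers to the new fibration. Put $\beta=\beta_s$. By Corollary 5.5, $\deg Q_\beta$ is bounded.

*Step 2: a section on the mirror.* Let $U\subset B$ be the smooth locus of $\mu$. It meets $B^s$ in the complement of a set of codimension at least 2. If $g$ is a local generator of $R'_\beta$ on an $s$-stable open subset of $U$, then $g\,s(g)/Q_\beta$ is a unit. Hence
$$e=Q_\beta\,g/s(g)$$
is a local generator of $R'_{2\beta}$.

Changing $g$ by a unit $\chi$ multiplies $e$ by $\chi/s(\chi)$, which equals 1 on $B^s$. So $e$ defines a nowhere vanishing section of $R'_{2\beta}$ on $B^s\cap U$. It is homogeneous of degree $\deg Q_\beta$.

Choose a generic $\theta$ whose GIT chamber has $\beta$ in its closure. Let $\mathcal L$ be the sheaf of functions of weight $2\beta$ on $\widehat B$. It is $\mathbb Q$-Cartier and nef over $B$, and $H^0(\widehat B,\mathcal L)=R'_{2\beta}$. By the local product structure in Proposition 3.8, $\mathcal L/\alpha\mathcal L$ is reflexive on $\widehat B^s$. We regard $e$ as a rational section of it. Its poles lie on the exceptional divisors $E$ of $\widehat B^s\to B^s$. Let $a_E$ be their orders.

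*Step 3: the poles are bounded.* Let $p$ be as in Lemma 5.2(ii), and grade $R'_p$ by Lemma 5.3. Let $g$ be a homogeneous element of weight $2k\beta$ and least degree. Then
$$\deg\big(g\,s(g)\big)=\operatorname{ord}\big(R'_{2k\beta}R'_{-2k\beta}\big).$$

The element $g$ is not divisible by $\alpha$. So on $B^s$ we have $g=\psi e^k$, where $\psi$ is a non-zero regular function with $\operatorname{ord}_E\psi\geq k\,a_E$. The function $g\,s(g)/Q_\beta^{2k}$ restricts to $\psi^2$. Up to a unit it is homogeneous, of degree at most $\deg(g\,s(g))$.

Lemma 5.2(ii) now gives $2k\,a_E\leq\deg(g\,s(g))$. Letting $k\to\infty$, we get $a_E\leq\|\beta\|_p$. Since $W_p=\langle s\rangle$, inequality (5.6) holds at $p$, and Proposition 5.4 bounds $\|\beta\|_p$.

*Step 4: extension.* The function $\varphi$ vanishes on every $E$. So $e\varphi^l$ is a non-zero regular section of $\mathcal L/\alpha\mathcal L$ for some bounded $l$. Kawamata–Viehweg vanishing gives $H^1(\widehat B,\mathcal L)=0$. Hence the section lifts to a non-zero element of $R'_{2\beta}$ of degree $\deg Q_\beta+l\deg\varphi$. For small $\epsilon$ this contradicts Lemma 3.3. ∎

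**Proof of Theorems A and B.** Take any sequence of pairwise non-isometric compact simply connected 3-Sasakian manifolds $\mathcal S_i$ of dimension $4n-1$. As in the proof of Theorem C, it suffices to establish the conclusions along a subsequence.

The cones $X_i$ are pairwise non-isomorphic, by uniqueness of Sasaki–Einstein metrics [NS]. Apply Theorem 4.2. By (R7) the rank is positive. By Theorem 6.1 we have $W=1$ for large $i$, so $X_i=X_i'$ and the torus acts on $X_i$ itself. The reductions $B_0$ are generated in degrees at most $m$, so by (R7) there are finitely many of them. This proves Theorem B.

The space $R_2$ is the complexified Lie algebra of the group of 3-Sasakian automorphisms [BG]. It contains the $\mu_u$, so that group has positive dimension.

It remains to show that $b_2(\mathcal S_i)>0$ for large $i$. The $V_i$ form a bounded family, so they have resolutions lying in finitely many smooth projective families. These resolutions have $H^1(\mathcal O)=H^2(\mathcal O)=0$. After stratification and finite base change, their Picard groups are constant in each family. So $\operatorname{Cl}(V_i)$, and its quotient $\operatorname{Cl}(B)$, are generated by prime divisors whose number and degrees are bounded independently of $i$.

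Choose a non-zero homogeneous $\varphi\in A$, of degree bounded independently of $i$, that vanishes on these divisors and on the walls. This is possible by Corollary 5.5. Then every $R_\lambda[1/\varphi]$ is free over $A[1/\varphi]$. By Proposition 3.8(iii), its generator is a unit of $R[1/\varphi]$.

Suppose $b_2(\mathcal S_i)=0$. Then $H^2(\mathcal S_i,\mathbb Z)=0$, since $\mathcal S_i$ is simply connected. The class group of $X_i$ embeds in this group, because $H^1(X_i\setminus0,\mathcal O)=0$. So $R$ is factorial, and every unit of $R[1/\varphi]$ is a constant times a product of powers of prime factors of $\varphi$.

These factors are homogeneous weight vectors of degree at most $\deg\varphi$. Since there are units of non-zero weight, one of the factors has non-zero weight. For large $i$ this contradicts Lemma 3.3. ∎

The Corollary follows, since the link of an analytically $\mathbb Q$-factorial isolated symplectic singularity of dimension at least six has $b_2=0$.

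**Remark 6.2.** The argument gives no effective bound on the number of exceptions and does not identify them. In particular, it leaves open whether an exotic sphere can be 3-Sasakian. In dimension seven Theorem C still holds, but the points used in Lemma 5.2(ii) and Corollary 5.5 may be the vertex, where Proposition 5.4 does not apply.
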